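# The growth rates of amenable groups fill an interval

Claude

*Autonomous unpublished manuscript*

**Abstract.** Arzhantseva, Guba and Guyot proved that the growth rate of an $m$-generated amenable group can be arbitrarily close to $2m-1$. We prove that it can be exactly any number in $[1,2m-1)$, and that the group can be chosen residually finite and torsion. In particular, every real number $\lambda\ge1$ is the growth rate of a Cayley graph. We also show that the growth rates of $m$-generated virtually metabelian groups are dense in $[1,2m-1]$. Finally, we realize all intermediate growth rates by amenable quotients of free and surface groups with arbitrary finite generating sets.

## 1. Introduction

Let $\Gamma$ be a group with a finite generating set $S$, and let $B(n)$ be the ball of radius $n$ in the word metric. The *growth rate* is
$$\omega(\Gamma,S)=\lim_{n\to\infty}|B(n)|^{1/n}.$$
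A quotient of $\Gamma$ is always equipped with the image of $S$.

Let $F$ be the free group with basis $A$, where $|A|=m\ge2$, and let $\Omega_m$ be the set of growth rates of quotients of $F$. Then $\Omega_m\subseteq[1,2m-1]$, and the value $2m-1$ is attained only by $F$ itself [GH97].

### Previous results

- Grigorchuk and de la Harpe [GH01] showed that $1$ is an accumulation point of $\Omega_m$. Bartholdi and de Cornulier [BC] found polycyclic groups of exponential growth whose growth rates tend to $1$.
- Shukhov [S] showed that growth rates of small cancellation groups accumulate at $2m-1$. Erschler [E] used small cancellation groups to obtain continuum many growth rates.
- Arzhantseva, Guba and Guyot [AGG] showed that the growth rates of *amenable* quotients of $F$ accumulate at $2m-1$, answering a question of de la Harpe. Their groups can be taken abelian-by-nilpotent and virtually metabelian.
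- For *subgroups* of free and surface groups, measured in the ambient metric, all intermediate growth rates were recently shown to occur [LWY, CLWY]. That is a different problem, since those numbers are not growth rates of Cayley graphs of the subgroups.

To our knowledge, it was not known whether $\Omega_m$ is dense in $[1,2m-1]$, or whether it contains any interval, even without an amenability requirement.

### New results

An *extension of $P$ by $Q$* has normal subgroup $P$ and quotient $Q$. A *$2$-group* is a group in which the order of every element is a power of $2$.

**Theorem A.** *Let $m\ge 2$. There are normal subgroups $N_\lambda\trianglelefteq F$, for $1\le\lambda<2m-1$, such that*
$$\omega(F/N_\lambda,A)=\lambda,$$
*and $N_\mu\le N_\lambda$ whenever $\lambda\le\mu$. Each $F/N_\lambda$ is residually finite, is a $2$-group, and is an extension of an elementary abelian $2$-group by a group of subexponential growth. In particular it is amenable.*

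*Consequently $\Omega_m=[1,2m-1]$, and the set of growth rates of $m$-generated amenable groups is exactly $[1,2m-1)$.*

There are only countably many finitely generated virtually metabelian groups, so they cannot realize every value. For this class, we extend the conclusion of [AGG] from the endpoint $2m-1$ to every point of the interval.

**Theorem B.** *The growth rates of the solvable, virtually metabelian quotients of $F$ are dense in $[1,2m-1]$.*

**Theorem C.** *Let $\Gamma$ be a nonabelian free group of finite rank, or the fundamental group of a closed orientable surface of genus at least $2$. Let $S$ be any finite generating set. Then every $\lambda\in[1,\omega(\Gamma,S))$ is the growth rate of an amenable torsion quotient of $\Gamma$.*

### Method

The *diagonal product* of quotients $\Gamma/N_x$ is $\Gamma/\bigcap_xN_x$. We construct a family of quotients of $F$ that have uniformly subexponential growth, but whose diagonal product has growth rate close to $2m-1$. We then show that if the members of such a family are added in a suitable order, the growth rate of the diagonal product varies continuously.

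Several ingredients come from earlier work. Diagonal products of decorated Grigorchuk groups were used by Kassabov and Pak [KP] to obtain continuum many values of other invariants. Our factors are built from permutational wreath products of the kind studied by Bartholdi and Erschler [BE]. We need a growth bound that is uniform in the position of the lamp, and we prove it by Bartholdi's weighted version [B] of Grigorchuk's contraction argument [G84]. Steps 1 and 2 of Section 5 adapt the self-avoiding paths of [AGG].

Apart from textbook facts, the proofs of Theorems A and B use only that the first Grigorchuk group is a $2$-group [G80]. All actions are on the right.

## 2. An intermediate value lemma

Fix $(\Gamma,S)$. For $N\trianglelefteq\Gamma$, let $\gamma_N(n)$ be the cardinality of the image of $B(n)$ in $\Gamma/N$. By submultiplicativity,
$$h(N):=\log\omega(\Gamma/N,S)=\inf_{n\ge1}\tfrac1n\log\gamma_N(n).\tag{1}$$
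If $N\le N'$, then $h(N)\ge h(N')$. Since $\Gamma/(N\cap N')$ embeds in $\Gamma/N\times\Gamma/N'$, any two normal subgroups satisfy
$$h(N\cap N')\le h(N)+h(N').\tag{2}$$

Let $(N_x)_{x\in X}$ be a nonempty family of normal subgroups. For $Z\subseteq X$ write $N_Z=\bigcap_{x\in Z}N_x$, with $N_\varnothing=\Gamma$. Define the *mesh* of the family to be
$$\delta=\inf_{n\ge1}\frac1n\log\max_{x\in X}\gamma_{N_x}(n).$$

**Lemma 1.** *Let $(N_x)_{x\in X}$ have mesh $\delta$, and let $K\trianglelefteq\Gamma$. There are subsets $Z_\alpha\subseteq X$, defined for $h(K)\le\alpha\le h(K\cap N_X)$ and nondecreasing in $\alpha$, such that*
$$|h(K\cap N_{Z_\alpha})-\alpha|\le\delta.$$

*Proof.* List the elements of $\Gamma$ as $g_1,g_2,\dots$, and put
$$\tau(x)=\sum_{i:\ g_i\in N_x}3^{-i}\in[0,\tfrac12],\qquad f(t)=h\big(K\cap N_{\{x:\ \tau(x)<t\}}\big).$$
The function $f$ is nondecreasing on $\mathbb R$. It equals $h(K)$ for $t\le0$ and $h(K\cap N_X)$ for $t\ge1$. We claim that
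$$f(t+)-f(t-)\le\delta\quad\text{for all }t.\tag{3}$$

Fix $n\ge1$, and choose $j$ with $B(2n)\subseteq\{g_1,\dots,g_j\}$. If $g_i$ is the first element that lies in exactly one of $N_x$ and $N_y$, then
$$|\tau(x)-\tau(y)|\ge3^{-i}-\sum_{l>i}3^{-l}=3^{-i}/2.$$
Put $\eta=3^{-j}/5$ and $Z=\{x:|\tau(x)-t|\le\eta\}$. Then all the subgroups $N_x$ with $x\in Z$ have the same intersection with $B(2n)$.

If $Z\neq\varnothing$, then $N_Z$ has this same intersection with $B(2n)$. The intersection determines which elements of $B(n)$ are identified in the quotient, so $\gamma_{N_Z}(n)=\gamma_{N_x}(n)$ for $x\in Z$. By (1),
$$h(N_Z)\le\tfrac1n\log\max_x\gamma_{N_x}(n).$$
This also holds if $Z=\varnothing$. By (2), $f(t+\eta)\le f(t-\eta)+h(N_Z)$. Hence $f(t+)-f(t-)\le\frac1n\log\max_x\gamma_{N_x}(n)$ for every $n$, which proves (3).

Let $t_\alpha=\inf\{t\ge0:f(t)\ge\alpha\}$. Both $\alpha$ and $f(t_\alpha)$ lie in $[f(t_\alpha-),f(t_\alpha+)]$. So $Z_\alpha=\{x:\tau(x)<t_\alpha\}$ has the required properties. ∎

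## 3. Grigorchuk groups with one lamp

Let $X=\{0,1\}^{\mathbb N}$, and let $a$ be the permutation of $X$ that changes the first digit. For permutations $g_0,g_1$ of $X$, let $(g_0,g_1)$ denote the permutation $iy\mapsto i(yg_i)$, where $i\in\{0,1\}$ and $y\in X$. Then $a(g_0,g_1)=(g_1,g_0)a$.

For $k\in\{0,1,2,\dots\}\cup\{\infty\}$, with the convention $\infty-1=\infty$, define recursively
$$b_0=c_0=(a,b_0),\qquad d_0=1,$$
$$b_k=(a,c_{k-1}),\qquad c_k=(a,d_{k-1}),\qquad d_k=(1,b_{k-1})\qquad(k\ge1).$$
Put $G_k=\langle a,b_k,c_k,d_k\rangle$. These groups belong to the family introduced in [G84], and $G_\infty$ is the first Grigorchuk group. We use three facts.

**(G1)** *We have $b_k^2=c_k^2=d_k^2=b_kc_kd_k=1$, so $V_k=\{1,b_k,c_k,d_k\}$ is an abelian group.*

Indeed, the three elements fix $111\cdots$. On each set $1^j0X$, two of them act by $1^j0y\mapsto1^j0(ya)$ and the third acts trivially.

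**(G2)** *Every orbit of $G_k$ in $X$ is infinite.*

The elements $b_k,c_k,d_k,ab_ka$ fix the first digit. Their second components generate $G_{k-1}$, or $G_0$ if $k=0$. Since $a$ changes the first digit, induction on $n$ shows that every $G_k$ is transitive on the prefixes of length $n$.

**(G3)** *$G_\infty$ is a $2$-group. For finite $k$, the group $G_k$ is solvable and virtually abelian.*

The first statement is proved in [G80]. For the second, $G_0$ is generated by two involutions, and $G_k$ embeds in $G_{k-1}\wr\mathbb Z/2$.

Now fix a finite group $\Lambda$, and let $\Lambda^{(X)}$ be the group of finitely supported functions $X\to\Lambda$. The group $\Lambda^{(X)}\rtimes G_k$ acts faithfully on $X\times\Lambda$ by
$$(y,\mu)g=(yg,\mu),\qquad(y,\mu)f=(y,\mu f(y))\qquad(g\in G_k,\ f\in\Lambda^{(X)}).$$
We also use the notation $(g_0,g_1)$ for permutations of $X\times\Lambda$, splitting this set according to the first digit.

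Let $\Phi=\Lambda*F(a,b,c,d)$, where the second factor is free of rank $4$. Give $\Phi$ the generating set $\Lambda\cup\{a,b,c,d\}$. For $x\in X$, define a homomorphism
$$\rho_{k,x}:\Phi\to\Lambda^{(X)}\rtimes G_k$$
as follows. It sends $a,b,c,d$ to $a,b_k,c_k,d_k$, and it sends $\sigma\in\Lambda$ to the function with value $\sigma$ at $x$ and value $1$ elsewhere. Let $H_{k,x}$ be its image, and put
$$\varepsilon_k=\limsup_{n\to\infty}\frac1n\log\max_{x\in X}|\rho_{k,x}(B_\Phi(n))|.$$

**Lemma 2.** *For each finite group $\Lambda$, we have $\varepsilon_\infty=0$, and $\varepsilon_k\to0$ as $k\to\infty$.*

*Proof.* Put $Y_{k,x}=\{x,xa\}V_k$. This is a $V_k$-invariant set of at most $8$ points in the orbit of $x$. Let $L_{k,x}\le H_{k,x}$ be the group of functions supported in $Y_{k,x}$. It is normalized by $V_k$.

Give the letters $a,b,c,d$, interpreted in $G_k$, the weights
$$|a|=3,\qquad|b|=5,\qquad|c|=4,\qquad|d|=3,$$
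and give all elements of $L_{k,x}$ weight $0$. For $g\in H_{k,x}$, let $\|g\|_{k,x}$ be the least total weight of an expression of $g$ as a product of these letters and elements.

Each of $|b|,|c|,|d|$ is at most the sum of the other two. By (G1), every $g$ therefore has an expression of least weight of the form
$$g=f_0v_0\,a\,f_1v_1\,a\cdots a\,f_pv_p,\qquad f_i\in L_{k,x},\quad v_i\in\{1,b,c,d\}.\tag{4}$$
Here $\|g\|_{k,x}=3p+\sum_i|v_i|$, with $|1|=0$. Define
$$\beta_k(n)=\max_x\#\{g\in H_{k,x}:\|g\|_{k,x}\le n\},\qquad e_k=\limsup_{n\to\infty}\tfrac1n\log\beta_k(n).$$
Counting the expressions (4) gives $\beta_k(n)\le\sum_{0\le p\le n/3}(4|\Lambda|^8)^{p+1}$. So every $e_k$, including $e_\infty$, is finite.

Suppose $k\ge1$, and let $y$ be obtained from $x$ by deleting the first digit. Then
$$Y_{k,x}=\{0y,1y\}V_k=\{0y,0(ya)\}\cup1(yV_{k-1})\subseteq0Y_{k-1,y}\cup1Y_{k-1,y}.$$
Hence each $f\in L_{k,x}$ has the form $(f',f'')$ with $f',f''\in L_{k-1,y}$.

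In (4), write every $f_i$ and $v_i$ as a pair, and move the $p$ displayed letters $a$ to the right. This gives
$$g=(g_0,g_1)a^p\qquad\text{with }g_0,g_1\in H_{k-1,y}.$$
Each pair contributes one of its components to $g_0$ and the other to $g_1$. The components of $f_i$ have weight $0$. For $v_i$ we have the following table.

| $v_i$ | $1$ | $b$ | $c$ | $d$ |
|---|---|---|---|---|
| components | $1,1$ | $a,c$ | $a,d$ | $1,b$ |
| total weight of the components | $0$ | $7$ | $6$ | $5$ |
| $3$ plus the weight of $v_i$ | $3$ | $8$ | $7$ | $6$ |

In each column, the ratio of the last two entries is at most $7/8$. Therefore
$$\|g_0\|_{k-1,y}+\|g_1\|_{k-1,y}\le\tfrac78\sum_{i=0}^p(3+|v_i|)=\tfrac78\big(\|g\|_{k,x}+3\big).$$
The element $g$ is determined by $g_0$, $g_1$ and the parity of $p$, so
$$\beta_k(n)\le2\sum_{\substack{i,j\ge0\\ i+j\le7(n+3)/8}}\beta_{k-1}(i)\,\beta_{k-1}(j).$$

For each $\eta>0$ there is a constant $C_\eta$ with $\beta_{k-1}(i)\le C_\eta\exp((e_{k-1}+\eta)i)$ for all $i$. The sum has at most $(n+4)^2$ terms, so $e_k\le\frac78e_{k-1}$. Thus $e_\infty=0$, and $e_k\le(7/8)^ke_0$ for finite $k$.

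Finally, every element of $\rho_{k,x}(B_\Phi(n))$ has weight at most $5n$, so $\varepsilon_k\le5e_k$. ∎

Although each $H_{k,x}$ grows slowly, the homomorphisms $\rho_{k,x}$ together can record any sequence of elements of $\Lambda$.

**Lemma 3.** *Fix $k$. There are letters $u_1,u_2,\dots\in\{a,b,c,d\}$ with the following property. For every $n$, a sequence $(\sigma_1,\dots,\sigma_n)\in\Lambda^n$ is determined by the family*
$$\big(\rho_{k,x}(u_1\sigma_1u_2\sigma_2\cdots u_n\sigma_n)\big)_{x\in X}.$$

*Proof.* By (G2) and König's lemma, the Schreier graph of an orbit contains a ray. That is, there are pairwise distinct points $x_0,x_1,\dots$ and letters $u_i$ such that $x_i=x_{i-1}u_i$, with $u_i$ interpreted in $G_k$.

Fix $1\le i\le n$, and apply $\rho_{k,x_i}(u_1\sigma_1\cdots u_n\sigma_n)$ to the point $(x_0,1)$. When $\sigma_j$ is applied, the first coordinate is $x_j$. So $\sigma_j$ has no effect unless $j=i$, and the final point is $(x_n,\sigma_i)$. ∎

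## 4. Transfer to other groups

**Definition.** Let $\lambda\ge1$. An *encoding of rate $\lambda$* for $(\Gamma,S)$ consists of

- a subgroup $\Pi\le\Gamma$ of finite index,
- a finite group $\Lambda$ and a homomorphism $\theta:\Pi\to\Phi=\Lambda*F(a,b,c,d)$,
- an integer $\ell\ge1$ and a subset $\Sigma\subseteq\Lambda$ with $|\Sigma|\ge\lambda^\ell$,

such that
$$u\sigma\in\theta(\Pi\cap B(\ell))\qquad\text{for all }u\in\{a,b,c,d\},\ \sigma\in\Sigma.\tag{5}$$

Given an encoding, let $T\ni1$ be a set of representatives of the right cosets of $\Pi$. Let $Q\le\operatorname{Sym}(T)$ be the image of $\Gamma$ under its action on these cosets. We write $H\wr Q=H^T\rtimes Q$.

**Proposition 4.** *Given an encoding of rate $\lambda$, there is for each $k\le\infty$ a family $(N_{k,x})_{x\in X}$ of normal subgroups of $\Gamma$ with the following properties, where $N_{k,Z}=\bigcap_{x\in Z}N_{k,x}$.*

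1. *The meshes $\delta_k$ of these families satisfy $\delta_\infty=0$, and $\delta_k\to0$ as $k\to\infty$.*
2. *For every $k$, we have $h(N_{k,X})\ge\log\lambda$.*
3. *For every $Z\subseteq X$, the group $\Gamma/N_{k,Z}$ is an extension of a subgroup of a Cartesian power of $\Lambda$ by a subgroup of $G_k\wr Q$. If $k=\infty$, the latter subgroup has subexponential growth.*
4. *If $\Lambda$ is abelian, then every $\Gamma/N_{k,Z}$ is residually finite.*

*Proof.* For $r\in T$ and $g\in\Gamma$, write $rg=\kappa(r,g)\,(r\cdot g)$ with $\kappa(r,g)\in\Pi$ and $r\cdot g\in T$. Then
$$\kappa(r,gg')=\kappa(r,g)\,\kappa(r\cdot g,g').$$
So we obtain the usual induced homomorphism
$$\psi_{k,x}:\Gamma\to H_{k,x}\wr Q,\qquad g\mapsto\Big(\big(\rho_{k,x}\theta\kappa(r,g)\big)_{r\in T},\ \bar g\Big),$$
where $\bar g$ is the image of $g$ in $Q$. Put $N_{k,x}=\ker\psi_{k,x}$.

*Part 1.* Let the integer $C\ge1$ bound the lengths in $\Phi$ of the elements $\theta\kappa(r,s)$, for $r\in T$ and $s\in S^{\pm1}$. If $g\in B(n)$, then every $\theta\kappa(r,g)$ lies in $B_\Phi(Cn)$. Hence
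$$\gamma_{N_{k,x}}(n)\le|Q|\cdot|\rho_{k,x}(B_\Phi(Cn))|^{|T|}.$$
This gives $\delta_k\le C|T|\varepsilon_k$. The data $C$, $T$ and $\Lambda$ do not depend on $k$, so Lemma 2 applies.

*Part 2.* Let $u_1,u_2,\dots$ be as in Lemma 3. Given $(\sigma_1,\dots,\sigma_n)\in\Sigma^n$, condition (5) provides $g\in\Pi\cap B(\ell n)$ with
$$\theta(g)=u_1\sigma_1\cdots u_n\sigma_n.$$
Since $\kappa(1,g)=g$, the coordinate of $\psi_{k,x}(g)$ at $1\in T$ is $\rho_{k,x}\theta(g)$. By Lemma 3, different sequences give different elements of $\Gamma/N_{k,X}$. Therefore $\gamma_{N_{k,X}}(\ell n)\ge|\Sigma|^n\ge\lambda^{\ell n}$.

*Part 3.* We may assume $Z\ne\varnothing$. The composition of $\psi_{k,x}$ with the projection $H_{k,x}\wr Q\to G_k\wr Q$ does not depend on $x$. Let $N^*$ be its kernel. Each $N^*/N_{k,x}$ embeds in $(\Lambda^{(X)})^T$, so $N^*/N_{k,Z}$ embeds in a Cartesian power of $\Lambda$. If $k=\infty$, then $h(N^*)\le h(N_{\infty,x})\le\delta_\infty=0$.

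*Part 4.* Suppose $\Lambda$ is abelian. Multiplying together the values of a function at all points with a given prefix of length $n$ defines a homomorphism
$$\Lambda^{(X)}\rtimes G_k\to\Lambda^{\{0,1\}^n}\rtimes\operatorname{Sym}(\{0,1\}^n).$$
These homomorphisms separate elements, because the functions are finitely supported. So each $H_{k,x}$ is residually finite, and hence so is $H_{k,x}\wr Q$. The group $\Gamma/N_{k,Z}$ embeds in a Cartesian product of such groups. ∎

## 5. Encodings of almost maximal rate

**Proposition 5.** *For every $\lambda\in[1,2m-1)$, the pair $(F,A)$ has an encoding of rate $\lambda$ in which $\Lambda$ is an elementary abelian $2$-group and $\Pi$ is normal of $2$-power index.*

*Proof.* Fix distinct letters $s,t\in A$. Let $\phi:F\to\mathbb Z$ be the exponent sum of $t$.

**Step 1: blocks.** For $r\ge3$, there are at least $(2m-1)^{r-3}$ reduced words of length $r$ that begin and end with $s$. Indeed, there are $2m-1$ choices in each of the positions $2,\dots,r-2$, and at least one choice in position $r-1$. Among these words there is a set $U$ on which $\phi$ is constant, with
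$$|U|\ge\frac{(2m-1)^{r-3}}{2r+1}.$$

Let $\tilde v$ be the word obtained from $v$ by interchanging $t$ and $t^{-1}$. Put
$$W=\{u\,t\,\tilde v:\ u,v\in U\},\qquad p=2r+1.$$
We call the elements of $W$ *blocks*. Each block is a reduced word of length $p$ that begins and ends with $s$, and $\phi$ takes the value $1$ on it. In particular, every concatenation of blocks is reduced.

We have $|W|^{1/(p+1)}=|U|^{1/(r+1)}$. Since $\lambda<2m-1$, we can fix $r$ so large that
$$|W|>\lambda^{p+1}.\tag{6}$$

**Step 2: self-avoiding paths.** A subword $z$ of a concatenation of blocks consists of some number $j\ge0$ of complete blocks and at most $2p$ other letters. Thus $\phi(z)\ge j-2p$. If $\phi(z)=0$, it follows that $z$ has length at most $2p^2+2p$.

The normal subgroups of $2$-power index in $F$ have trivial intersection. Choose such a subgroup $M$ containing no nontrivial element of length at most $2p^2+2p$, and put $R=M\cap\ker\phi$. Then no nonempty subword of a concatenation of blocks lies in $R$.

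Let $\mathcal C$ be the Cayley graph of $F/R$. It has one edge from $v$ to $vq$ for each pair $(v,q)\in F/R\times A$. Call $\phi(v)$ the *height* of the vertex $v$. There are at most $[F:M]$ vertices of each height.

Identify a word $w$ with the path in $\mathcal C$ that starts at $1$ and reads $w$. Let $[w]$ be the set of edges that this path crosses an odd number of times, counting both directions.

Let $W^n$ be the set of the $|W|^n$ concatenations of $n$ blocks. Each $w\in W^n$ is a self-avoiding path that stays at heights at least $-p$ and ends at height $n$. A self-avoiding path starting at $1$ is determined by its set of edges. Hence
$$w\mapsto[w]\ \text{ is injective on }W^n.\tag{7}$$

**Step 3: control loops and data loops.** Let $o$ be the order of $s$ in $F/R$. It is finite because $\phi(s)=0$. For $i=1,2,3,4$, put
$$z_i=t^{-p-i}s^ot^{p+i}\in R,$$
and let $e_i$ be the $s$-edge starting at the vertex $t^{-p-i}$. Call $e_1,\dots,e_4$ the *control edges*. The loop $z_i$ crosses $e_i$ exactly once, in the positive direction. It crosses no other control edge, since all of its $s$-edges are at height $-p-i$.

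Call a path *clean* if it crosses no control edge. For each vertex of height $0$ that can be joined to $1$ by a clean path, fix one clean path from it to $1$. There are finitely many such vertices. Let the integer $C$ bound the lengths of these paths and of $z_1,\dots,z_4$.

The constant $C$ does not depend on $n$. So by (6) we can fix $n$ such that
$$\frac{|W|^n}{[F:M]}\ge\lambda^\ell,\qquad\text{where }\ell=(p+1)n+2C.$$
There is then a set $D\subseteq W^n$ of at least $\lambda^\ell$ paths with a common endpoint.

For $w\in D$, the path $wt^{-n}$ stays at heights at least $-p$, so it is clean. It ends at a vertex of height $0$. Append the chosen clean path back to $1$, and call the resulting loop $\hat w$. This loop is clean and has length at most $\ell-C$.

The same path has been appended to every $w\in D$. So the sets $[\hat w]$ are the symmetric differences of the sets $[w]$ with one fixed set. By (7), the sets $[\hat w]$, for $w\in D$, are pairwise distinct.

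**Step 4: the homomorphism.** Choose $j$ with $2^j>2\ell$, and put
$$\Pi=M\cap\phi^{-1}(2^j\mathbb Z).$$
This is a normal subgroup of $2$-power index that contains $R$. Let $\mathcal C'$ be the finite Cayley graph of $F/\Pi$.

The covering $\mathcal C\to\mathcal C'$ is injective on the subgraph spanned by the vertices with heights in $[-\ell,\ell]$. This subgraph contains all the loops $z_i$ and $\hat w$. We may therefore regard these loops and the control edges as lying in $\mathcal C'$, with the properties from Step 3 unchanged.

Let $\Lambda$ be the elementary abelian $2$-group whose basis is the set of non-control edges of $\mathcal C'$. We label the edges of $\mathcal C'$ by elements of $\Phi=\Lambda*F(a,b,c,d)$. The label of a path is the product of the labels of its edges, with a label inverted when its edge is crossed backwards.

Label each non-control edge by the corresponding basis element of $\Lambda$. The label of $z_i$ then has the form $\xi_i\cdot\operatorname{label}(e_i)\cdot\xi_i'$, where $\xi_i,\xi_i'\in\Lambda$ are already determined. So we can choose the labels of $e_1,\dots,e_4$ to make the labels of $z_1,\dots,z_4$ equal to $a,b,c,d$, respectively.

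Reading the labels of loops at $1$ defines a homomorphism
$$\theta:\Pi=\pi_1(\mathcal C',1)\to\Phi.$$
For $w\in D$, the element $\theta(\hat w)$ lies in $\Lambda$ and is the product of the basis elements in $[\hat w]$. Hence the set $\Sigma=\{\theta(\hat w):w\in D\}$ has $|D|\ge\lambda^\ell$ elements. The elements $z_i\hat w$ lie in $\Pi\cap B(\ell)$, and their images under $\theta$ are all the products required in (5). ∎

## 6. Proofs of the theorems

### Proof of Theorem A

Call $N\trianglelefteq F$ *admissible* if both of the following hold:

- $F/N$ is residually finite and is a $2$-group;
- there is a normal subgroup $N^*$ of $F$ containing $N$ such that $N^*/N$ is an elementary abelian $2$-group and $h(N^*)=0$.

If $N$ and $N'$ are admissible, then so is $N\cap N'$. For the first condition, embed $F/(N\cap N')$ in $F/N\times F/N'$. For the second, use $N^*\cap N'^*$ and (2).

For an encoding given by Proposition 5, $Q$ is a finite $2$-group, so $G_\infty\wr Q$ is a $2$-group by (G3). Parts 3 and 4 of Proposition 4 then show that every $N_{\infty,Z}$ is admissible.

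Choose numbers $1=\lambda_0<\lambda_1<\lambda_2<\cdots$ tending to $2m-1$. Let $N_1$ be the subgroup of $F$ generated by all squares. Then $F/N_1\cong(\mathbb Z/2)^m$, so $N_1$ is admissible and $h(N_1)=0$.

Suppose that nested admissible subgroups $N_\lambda$ with $h(N_\lambda)=\log\lambda$ have been defined for $1\le\lambda\le\lambda_j$. Put $K=N_{\lambda_j}$, and take an encoding of rate $\lambda_{j+1}$ from Proposition 5. By Proposition 4, the family $(N_{\infty,x})_{x\in X}$ has mesh $0$, and
$$h(K\cap N_{\infty,X})\ge h(N_{\infty,X})\ge\log\lambda_{j+1}.$$
Apply Lemma 1 to this family and to $K$, and define
$$N_\lambda=K\cap N_{\infty,Z_{\log\lambda}}\qquad\text{for }\lambda_j<\lambda\le\lambda_{j+1}.$$
These subgroups are admissible, lie in $K$, and decrease as $\lambda$ increases. Since the mesh is $0$, they satisfy $h(N_\lambda)=\log\lambda$ exactly. By induction, this defines $N_\lambda$ for all $\lambda\in[1,2m-1)$.

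Abelian groups and groups of subexponential growth are amenable, and amenability is preserved by extensions. So each $F/N_\lambda$ is amenable. It maps onto $(\mathbb Z/2)^m$, so it requires exactly $m$ generators. The remaining value $2m-1$ is attained only by $F$ [GH97], which is not amenable. ∎

### Proof of Theorem B

Fix $\lambda\in[1,2m-1)$ and an encoding of rate $\lambda$ from Proposition 5. For finite $k$, apply Lemma 1 to the family $(N_{k,x})_{x\in X}$, with $K=F$ and $\alpha=\log\lambda$. This is allowed by part 2 of Proposition 4. We obtain a set $Z\subseteq X$, depending on $k$, such that
$$|h(N_{k,Z})-\log\lambda|\le\delta_k.$$
By part 1, $\delta_k\to0$.

The group $G_k\wr Q$ is solvable and virtually abelian, by (G3) and because $Q$ is a finite $2$-group. By part 3, $F/N_{k,Z}$ is an extension of an abelian group by a subgroup of $G_k\wr Q$. It is therefore solvable and virtually metabelian. ∎

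### Proof of Theorem C

The group $\Gamma$ is torsion-free, non-elementary and hyperbolic, and its finitely generated subgroups are quasiconvex. We use three results.

**(a)** The numbers $\limsup_n|P\cap B(n)|^{1/n}$, where $P$ ranges over the finitely generated free subgroups of $\Gamma$, are dense in $[1,\omega(\Gamma,S)]$. This is [CLWY, Theorem A], applied to the Cayley graph of $(\Gamma,S)$.

**(b)** Let $P$ be a quasiconvex subgroup of infinite index in a non-elementary torsion-free hyperbolic group. Then there is an element $g$ of infinite order with $\langle P,g\rangle=P*\langle g\rangle$ [A].

**(c)** Every finitely generated subgroup of $\Gamma$ is a retract of a subgroup of finite index. This goes back to M. Hall and P. Scott. It is proved in [W] for all limit groups, which include the groups considered here.

Fix $\lambda\in[1,\omega(\Gamma,S))$. By (a), there is a finitely generated free subgroup $P$ with
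$$\lambda<\limsup_n|P\cap B(n)|^{1/n}<\omega(\Gamma,S).$$
In particular, $P$ is nontrivial and has infinite index.

Take $g$ as in (b). The subgroup $P*\langle g^2\rangle$ has infinite index in $P*\langle g\rangle$, hence in $\Gamma$, so (b) applies to it again. After four such steps we have a subgroup
$$P'=P*F(a,b,c,d)\le\Gamma.$$
By (c), there is a subgroup $\Pi$ of finite index with a retraction $\Pi\to P'$.

Let the integer $C$ bound the $S$-lengths of $a,b,c,d$. Choose $n$ with $|P\cap B(n)|\ge\lambda^{n+C}$. Since $P$ is residually finite, there is a homomorphism from $P$ to a finite group $\Lambda$ that is injective on $P\cap B(n)$. Let $\Sigma$ be the image of $P\cap B(n)$, let $\ell=n+C$, and let $\theta$ be the composition
$$\Pi\to P*F(a,b,c,d)\to\Lambda*F(a,b,c,d).$$
This is an encoding of rate $\lambda$.

Proposition 4 with $k=\infty$ and Lemma 1 with $K=\Gamma$ now give a quotient of $\Gamma$ with growth rate exactly $\lambda$. A Cartesian power of a finite group is locally finite. So this quotient is an extension of a locally finite group by a torsion group of subexponential growth, and hence it is amenable and torsion. ∎

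## 7. Remarks

1. Suppose that $\Gamma$ is finitely generated and large, meaning that a subgroup of finite index maps onto a nonabelian free group. Then some subgroup of finite index maps onto $(\mathbb Z/2)*F(a,b,c,d)$. Taking $\Sigma=\Lambda=\mathbb Z/2$ gives an encoding of rate $2^{1/\ell}$ for some $\ell$. So for every finite generating set, the growth rates of the amenable quotients of $\Gamma$ contain an interval $[1,c]$ with $c>1$.

2. For $\lambda>1$, the groups in Theorem A are infinite finitely generated torsion groups, so they are not elementary amenable. Theorem B shows that elementary amenable groups give a dense set of growth rates. We do not know whether they give every value in $[1,2m-1)$.
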